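\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathsf p}
\newcommand{\fh}{\mathsf h}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\init}{\mathrm{in}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Euler equations for a hard-core Bose gas at fixed density]{Derivation of the Compressible Euler Equations for the Expansion of a One-Dimensional Hard-core Bose Gas at Fixed Density}
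\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study hard-core bosons on the line with a repulsive pair force that is a convex function of the distance. The interaction, the density and Planck's constant are fixed and of arbitrary size, and only space and time are rescaled. At zero temperature, we prove that the mass, momentum, and energy densities of the many-body Schr\"odinger dynamics converge to the solution of the compressible Euler equations for as long as this solution is expanding. The pressure is the exact ground state pressure of the interacting gas, which we show to be convex in the specific volume. The result holds for all times when the initial data are nowhere compressive, in particular for a ground state released from a box. No ergodic hypothesis, noise, integrability, or small parameter is used. The main step is an inequality valid for all states of bounded energy per particle: the dynamical pressure is at least the ground state pressure. It follows from the subharmonicity of certain expectation values as functions of real and imaginary time.
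\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $N$ identical bosons move on the real line, with mass and Planck's constant equal to one. The particles have hard cores of diameter $a\ge0$ and repel each other through a pair potential $V$. Since they cannot pass one another, a wave function is determined by its restriction to
\[
\cD_N:=\{X=(x_1,\dots,x_N)\in\R^N\mid x_{j+1}-x_j>a\text{ for }1\le j<N\}.
\]
The Hamiltonian is
\begin{equation}\label{def:H}
H_N=-\tfrac12\Delta+W_N,\qquad W_N(X)=\sum_{i<j}V(x_j-x_i),
\end{equation}
with form domain $H^1_0(\cD_N)\cap L^2(W_N\dd X)$. The same operator describes spinless fermions \cite{Gi}. Throughout the paper we assume that
\begin{equation}\label{ass:V}
0\le V\in C^2((a,\infty)),\quad V''\text{ is nonnegative and nonincreasing},\quad \int_{a+1}^\infty V<\infty .
\end{equation}
Thus the force $-V'$ is nonnegative and convex, and $rV(r)\to0$ as $r\to\infty$. The gas is prepared at zero temperature in a region of length of order $N$, and is then released.

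\subsection{Scalings and models}
We measure lengths and times in units of $N$, and set
\[
\psi_{N,t}:=e^{-iNtH_N}\psi_N^\init,\qquad \|\psi_N^\init\|_{L^2}=1,\qquad \av{F}_t:=\int F|\psi_{N,t}|^2\dd X .
\]
Neither $a$ nor $V$ depends on $N$. This is the hydrodynamic scaling of Morrey \cite{Mo}. In macroscopic variables the effective Planck constant, the range of the interaction and the interparticle distance are all of order $1/N$, and the interaction has no mean-field prefactor.

Assumption \eqref{ass:V} covers the potentials $\lambda r^{-s}$ with $s>1$, among them the dipolar and van der Waals repulsions. It also covers $\lambda e^{-r}$, $\lambda e^{-r}/r$ and $\lambda(r_0-r)_+^3$. In each case $\lambda\ge0$ and $a\ge0$ are arbitrary. Apart from special cases, such as hard rods and the Calogero--Sutherland gases, these systems are not expected to be integrable.

\subsection{Local conserved quantities}
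We describe a configuration by its position and velocity profiles in the mass variable $y\in(0,1)$,
\[
\xi_X(y):=\frac{x_j}N,\qquad u_X(y):=\operatorname{Im}\frac{\pa_j\psi_{N,t}(X)}{\psi_{N,t}(X)},\qquad j=\lceil Ny\rceil ,
\]
with $u_X:=0$ where the wave function vanishes. The mean profiles are
\[
\xi_N(t):=\av{\xi_X}_t,\qquad u_N(t):=\av{u_X}_t .
\]
The mass, momentum, and energy densities are the measures on $\R$ whose integrals against $\varphi\in C_b(\R)$ are
\begin{align*}
\rho_{N,t}[\varphi]&:=\frac1N\sum_j\int\varphi(\tfrac{x_j}N)\,|\psi_{N,t}|^2\dd X,\\
J_{N,t}[\varphi]&:=\frac1N\sum_j\int\varphi(\tfrac{x_j}N)\operatorname{Im}(\overline{\psi_{N,t}}\,\pa_j\psi_{N,t})\dd X,\\
E_{N,t}[\varphi]&:=\frac1{2N}\sum_j\int\varphi(\tfrac{x_j}N)\Big(|\pa_j\psi_{N,t}|^2+\sum_{i\ne j}V(|x_i-x_j|)|\psi_{N,t}|^2\Big)\dd X .
\end{align*}

\subsection{The compressible Euler equations and expanding flows}
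For $v>a$, let $E_N^{\rm box}(v)$ be the ground state energy of $H_N$ in the Dirichlet box $(0,Nv)$. The specific internal energy and the pressure are
\begin{equation}\label{def:e}
e(v):=\lim_{N\to\infty}N^{-1}E_N^{\rm box}(v),\qquad P(v):=-e'(v).
\end{equation}
Theorem \ref{thm:eos} shows that they are well defined. The expected limit is the system
\[
\pa_t\rho+\pa_xJ=0,\qquad \pa_tJ+\pa_x\big(J^2/\rho+P(1/\rho)\big)=0 .
\]
We use its Lagrangian form. If $\xi(t,y)$ is the position of the fluid element $y$, and $u=\pa_t\xi$, $v=\pa_y\xi$, then
\begin{equation}\label{eq:euler}
\pa_tv=\pa_yu,\qquad \pa_tu+\pa_yP(v)=0 ,
\end{equation}
with zero pressure at the vacuum boundaries $y=0,1$. The energy is
\[
\cE(t):=\int_0^1\Big(\tfrac12u(t,y)^2+e(v(t,y))\Big)\dd y .
\]
The profile $\xi(t,\cdot)$ is always nondecreasing, and $v$ always denotes its almost everywhere derivative.

We call $(\xi_0,u_0)\in L^2(0,1)^2$ \emph{admissible} if $\xi_0$ is locally absolutely continuous and $v_0:=\xi_0'\ge v_*$ for some constant $v_*>a$. Its energy is denoted by $\cE_0$. An \emph{expanding flow} on $[0,T)$ with these data is a map $\xi\in C^1([0,T);L^2(0,1))$ with $\xi(0)=\xi_0$ and $u(0)=u_0$ such that, for every $t$,
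\begin{enumerate}[(E1)]
\item $u(t,\cdot)$ is nondecreasing;
\item $\int_0^1u(t)=\int_0^1u_0$, and $\int_y^1u(t)=\int_y^1u_0+\int_0^tP(v(s,y))\dd s$ for a.e.\ $y$;
\item $\cE(t)\le\cE_0$.
\end{enumerate}
Conditions (E2) and (E3) define a weak solution of System \eqref{eq:euler} whose energy does not exceed its initial value. Condition (E1) says that no fluid element is being compressed. It implies $v(t)\ge v(s)\ge v_*$ for $t\ge s$. Centered rarefaction waves of any strength, their interactions, and the formation of vacuum are allowed.

\subsection{Literature overview}
\subsubsection{Mean-field and semiclassical regimes}
Euler-type equations were obtained from quantum many-body dynamics in \cite{GP,CSWZ,ChSZ}. Our starting point is the work of Chong, Shen and Zhang \cite{CSZ}, who derive the compressible Euler equations for a three-dimensional Bose gas whose potential approaches a hard core. Their gas is dilute, the effective Planck constant is at least a negative power of $\ln N$, and the pressure is determined by two-body scattering. The proof passes through the Gross--Pitaevskii equation. At fixed density there is no such intermediate equation, and the pressure is an $N$-body quantity.

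\subsubsection{The hydrodynamic limit at fixed density}
For classical particles, Olla, Varadhan and Yau \cite{OVY} carried out Morrey's program after adding a weak noise to the dynamics. The closest quantum result is due to Nachtergaele and Yau \cite{NY}. They derive smooth Euler flows for interacting fermions in three dimensions, assuming that translation-invariant stationary states are Gibbs states and that two a priori cutoff bounds hold along the evolution. The unconditional results in the literature known to us use exact solvability. Examples are hard rods \cite{BDS}, harmonic chains \cite{BHO,Ha} and the Toda lattice \cite{AN}. See \cite{PS} for a recent account of the classical problem.

\subsubsection{Convexity and comparison methods}
Several of our tools have well-known antecedents. Brascamp and Lieb \cite{BL} propagated log-concavity to ground states by the Trotter formula. The third-order convexity that we propagate is in the spirit of the GHS inequality \cite{GHS} and of its analytic form due to Ellis and Newman \cite{EN}. Flows of convex cooperative vector fields are studied in \cite{KMS}. Section \ref{sec:pressure} adapts the perturbed test function method of homogenization theory \cite{Ev}. Section \ref{sec:unique} is a version of the relative entropy method \cite{Da,DP}, whose favorable sign for rarefaction waves is exploited in \cite{Ch,FK}.

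\subsection{Main results}
We begin with the equation of state.

\begin{theorem}[Equation of state]\label{thm:eos}
The limit \eqref{def:e} exists for all $v>a$ and is continuously differentiable. The pressure $P$ is a convex, strictly decreasing bijection from $(a,\infty)$ onto $(0,\infty)$.
\end{theorem}

The next theorem is the main result of the paper. Here and below, $\|\cdot\|$ is the norm of $L^2(0,1)$.

\begin{theorem}[Euler limit]\label{thm:main}
Let $(\xi_0,u_0)$ be admissible, and let $\xi$ be an expanding flow on $[0,T)$, $T\le\infty$, with these data. Suppose that, as $N\to\infty$,
\begin{equation}\label{ass:data}
\av{\|\xi_X-\xi_0\|^2}_0\to0,\qquad u_N(0)\rightharpoonup u_0\ \text{ in }L^2,\qquad \tfrac1N\av{\psi_N^\init,H_N\psi_N^\init}\to\cE_0 .
\end{equation}
Then the following statements hold for every $t\in[0,T)$.
\begin{enumerate}[$(i)$]
\item The profiles converge strongly:
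\[
\av{\|\xi_X-\xi(t)\|^2+\|u_X-u(t)\|^2}_t\longrightarrow0 .
\]
\item The mass, momentum, and energy densities converge. For all $\varphi\in C_b(\R)$,
\[
\big(\rho_{N,t}[\varphi],\,J_{N,t}[\varphi],\,E_{N,t}[\varphi]\big)\longrightarrow\int_0^1\varphi(\xi(t,y))\,\big(1,\ u,\ \tfrac12u^2+e(v)\big)(t,y)\dd y .
\]
\end{enumerate}
\end{theorem}

The hypotheses are satisfied, globally in time, for a large class of data. Put
\[
\Phi(v):=\int_v^\infty\sqrt{-P'(s)}\dd s ,
\]
which is finite by Estimate \eqref{est:decay} below.

\begin{theorem}[Global flows and free expansion]\label{thm:global}\leavevmode
\begin{enumerate}[$(i)$]
\item For all admissible data there are states $\psi_N^\init$ satisfying \eqref{ass:data}.
\item Let $(\xi_0,u_0)$ be admissible with $u_0,v_0$ bounded, and suppose that both Riemann invariants $u_0\pm\Phi(v_0)$ are nondecreasing. Then there is a unique expanding flow on $[0,\infty)$ with these data.
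\item Let $\psi_N^\init$ be the ground state of $H_N$ in the box $(0,Nv_0)$, for any constant $v_0>a$. Then the conclusions of Theorem \ref{thm:main} hold for all $t\ge0$, with $\xi_0(y)=v_0y$ and $u_0=0$.
\end{enumerate}
\end{theorem}

In the proof of Theorem \ref{thm:main}, the ergodic hypothesis is replaced by the following inequality. It requires no preparation of the initial state.

\begin{theorem}[Pressure inequality]\label{thm:pressure}
Assume only that
\begin{equation}\label{ass:bounded}
\sup_N\Big(\tfrac1N\av{\psi_N^\init,H_N\psi_N^\init}+\av{\|\xi_X\|^2}_0\Big)<\infty .
\end{equation}
Then, along a subsequence, $\xi_N(t)\rightharpoonup\xi(t)$ for all $t\ge0$, with $\xi\in\mathrm{Lip}([0,\infty);L^2(0,1))$. Every such limit satisfies $\pa_tu+\pa_yp=0$, where $p:=\pa_t^2\int_y^1\xi$ is a measure on $(0,\infty)\times(0,1)$ and
\[
p\ \ge\ P(v)\dd t\dd y .
\]
More precisely, for every supporting line $s\mapsto\alpha-\beta s$ of the convex function $P$,
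\begin{equation}\label{est:pressure}
p+\beta\,\pa_y\xi\ge\alpha\qquad\text{in the sense of distributions.}
\end{equation}
\end{theorem}

\begin{remark}
Condition \eqref{ass:data} prescribes the energy only to leading order. It allows arbitrary excitations of total energy $o(N)$, and says nothing else about the correlations in $\psi_N^\init$. The convergence of the energy density shows that no heat is produced: the gas stays locally at its ground state energy while its density changes by a finite amount.
\end{remark}

\begin{remark}
The hypothesis in Theorem \ref{thm:global}$(ii)$ is the classical condition for the absence of shocks. For smooth data on the line and the usual pressure laws, it is necessary and sufficient for a global classical solution \cite{Lax,CPZ}.
\end{remark}

\begin{remark}
Our results are one-dimensional and give no rate of convergence, so they do not contain those of \cite{CSZ}. Smooth flows with regions of compression are not covered by Theorem \ref{thm:main}. For these we obtain only Theorem \ref{thm:pressure}, and convergence would require an upper bound on $p$ that we do not prove.
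\end{remark}

\subsection{Outline, novelties, and notations}
\subsubsection{Outline}
Let $\chi_m(X)=\sum_{j>m}x_j$. By Newton's law, the acceleration of $\chi_m$ is the force that the first $m$ particles exert on the others, that is, the pressure at the mass point $m/N$. We compare this acceleration in real and in imaginary time.

\smallskip\noindent\textbf{Step 1. Convexity in imaginary time.}
In Section \ref{sec:convex} we evolve $\chi_m$ for a time $\tau$ by the ground state diffusion of the gas under a constant external pressure $q$. The resulting function $g_{\tau,m}(X)$ is jointly convex in $X$ and $q$. In Section \ref{sec:eos}, convexity in $q$ gives the convexity of $P$.

\smallskip\noindent\textbf{Step 2. From imaginary time to real time.}
In Section \ref{sec:pressure}, convexity in $X$ shows that the rescaled expectation $A(t,\tau,y)$ of $g_{\tau,m}$ at real time $t$ is subharmonic in $(t,\tau)$. The diffusion obeys a maximum principle, and comparison with ground states of subsystems gives the second inequality in
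\[
\pa_t^2A\ \ge\ -\pa_\tau^2A\ \ge\ P(-\pa_y^2A)-q\qquad(N\to\infty).
\]
Letting $\tau\to0$ and $q\to0$ yields Theorem \ref{thm:pressure}.

\smallskip\noindent\textbf{Step 3. Identification of the limit.}
In Section \ref{sec:unique} we show that an excess pressure can only decrease the energy relative to an expanding flow, so a lower bound on $p$ suffices. Section \ref{sec:proofs} assembles the proofs, and the appendices construct initial states and global flows.

\subsubsection{Novelties}
The new ingredients are the convexity in Proposition \ref{prop:diffusion}, the subharmonicity in Proposition \ref{prop:subharmonic}, and their use in place of a classification of stationary states. Local equilibrium has to be established only in imaginary time, where the dynamics is dissipative.

\subsubsection{Notations}
\begin{itemize}
\item $R_N:=x_N-x_1$, and $\Sigma_N:=\{X\in\R^N\mid\sum_jx_j=0\}$. Note that $\|\xi_X\|=N^{-3/2}|X|$.
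\item $\gamma_h$ is the centered Gaussian density on $\R^N$ with covariance $h\,\mathrm{Id}$.
\item A function on $\R^N$ is translation invariant if it is constant in the direction $(1,\dots,1)$.
\item Order and convexity of vector-valued maps are understood componentwise.
\item $w=(w_j)_{j\le N}$ is a standard Brownian motion in $\R^N$, with expectation $\EE$.
\end{itemize}

\section{The Ground State Diffusion and its Convexity}\label{sec:convex}

\subsection{Fluxes and regularization}
For $0\le m\le N$ let $\chi_m(X):=\sum_{j>m}x_j$. Conversely, every $\chi=(\chi_0,\dots,\chi_N)\in\R^{N+1}$ determines a configuration by $x_j=\chi_{j-1}-\chi_j$. In this way we regard functions of $X$ as functions of $\chi$. The \emph{flux} of a translation invariant function $U$ is
\[
\fp_m[U]:=-\sum_{j>m}\pa_jU,\qquad 0\le m\le N .
\]
It vanishes for $m=0,N$, and it does not change when an affine sequence is added to $\chi$. The configuration determined by the vector $\fp[U]$ is $-\nabla U$. For example,
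\begin{equation}\label{eq:flux}
\fp_m[W_N]=-\sum_{i\le m<j}V'(x_j-x_i),\qquad \fp_m[R_N]=-\mathbf 1_{0<m<N}.
\end{equation}
A map $F$ with values in $\R^{N+1}$ is \emph{cooperative} if $F_m(\chi)\le F_m(\chi')$ whenever $\chi\le\chi'$ and $\chi_m=\chi_m'$. Let $\cC_N$ be the convex cone of functions on $\R^N$ that are translation invariant, convex and bounded below, have a Lipschitz gradient, and whose flux is convex and cooperative.

To avoid boundary terms we regularize $W_N$. For $0<\eps\le1$ set
\[
\widetilde W_N^\eps(X):=\inf_{Y\in\cD_N}\Big\{W_N(Y)+\frac{|X-Y|^2}{2\eps}\Big\},\qquad W_N^\eps:=\gamma_{\eps^2}*\widetilde W_N^\eps .
\]
Since $W_N$ is convex, its Moreau envelope satisfies $0\le\nabla^2\widetilde W^\eps_N\le1/\eps$. It is bounded below by $\operatorname{dist}(X,\cD_N)^2/(2\eps)$ and increases to $W_N$ on $\cD_N$ as $\eps\downarrow0$. Hence $W_N^\eps$ is smooth, its derivatives of order at least two are bounded, and
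\begin{equation}\label{est:mollify}
0\le W_N^\eps-\widetilde W_N^\eps\le N\eps/2 .
\end{equation}

Let $N\ge2$, $q>0$ and $U_q:=W_N^\eps+qR_N$. On $\Sigma_N$ we have $U_q\ge c|X|-C$, with $c,C>0$ independent of $\eps$. Therefore $-\frac12\Delta+U_q$ has a unique positive normalized ground state $e^{-S}$ in $L^2(\Sigma_N)$. We write $\mu^\eps_{N,q}:=e^{-2S}\dd X$ for its law on $\Sigma_N$, and extend $S$ to $\R^N$ by translation invariance. The ground state diffusion and its generator are
\begin{equation}\label{eq:sde}
\mathrm dX_\tau=-\nabla S(X_\tau)\dd\tau+\mathrm dw_\tau,\quad X_0=X,\qquad \cL=\tfrac12\Delta-\nabla S\cdot\nabla .
\end{equation}
The projection of $X_\tau$ on $\Sigma_N$ is reversible with respect to $\mu^\eps_{N,q}$, and the orthogonal component is a one-dimensional Brownian motion.

\begin{prop}\label{prop:diffusion}
We have $S\in\cC_N$, and all derivatives of $S$ grow at most polynomially. Moreover:
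\begin{enumerate}[$(i)$]
\item The function $g_{\tau,m}(X):=\EE\,\chi_m(X_\tau)$ is jointly convex in $(X,q)$, and $(\pa_N-\pa_1)g_{\tau,m}\ge0$. It is smooth in $X$ with polynomially bounded derivatives, and $\pa_\tau g_{\tau,m}=\cL g_{\tau,m}$.
\item The distance between two solutions of \eqref{eq:sde} driven by the same $w$ is nonincreasing. Also, $\EE|X_\tau-\EE X_\tau|^2\le N\tau$.
\item We have $\cL(-\nabla S)=\nabla U_q$. In particular,
\begin{equation}\label{eq:newton}
\cL\chi_m=\fp_m[S],\qquad \cL\,\fp_m[S]=q\mathbf 1_{0<m<N}-\fp_m[W_N^\eps].
\end{equation}
\end{enumerate}
\end{prop}

\subsection{Preliminary lemmas}
The first lemma is a pathwise form of the result of \cite{KMS}.

\begin{lem}\label{lem:flow}
Let $F(\zeta,\lambda)$ be Lipschitz and cooperative in $\zeta\in\R^{N+1}$, and jointly convex in $\zeta$ and a parameter $\lambda$. For any continuous path $\omega$, the solution of
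\[
\zeta(s)=\zeta_0+\int_0^sF(\zeta(s'),\lambda)\dd s'+\omega(s)
\]
is jointly convex in $(\zeta_0,\lambda)$. It does not decrease when $\zeta_0$ or $F$ is increased.
\end{lem}

\begin{proof}
For small $\delta>0$ the map $\zeta\mapsto\zeta+\delta F(\zeta,\lambda)$ is order preserving and jointly convex. An order preserving convex function of a convex map is convex. The assertions therefore hold for the explicit Euler scheme, and pass to the limit $\delta\to0$.
\end{proof}

\begin{lem}\label{lem:W}
We have $W_N^\eps\in\cC_N$ and $\fp[W_N^\eps]\ge0$. For $0\le m_1<m<m_2\le N$,
\begin{equation}\label{est:block}
\fp_m[W_N^\eps](X)\ge\fp_{m-m_1}[W^\eps_{m_2-m_1}](x_{m_1+1},\dots,x_{m_2}).
\end{equation}
\end{lem}

\begin{proof}
Write $\fp=\fp[W_N]$. By Identity \eqref{eq:flux} it is convex and nonnegative on $\cD_N$, and
\[
\pa_k\fp_m=\sum_{j>m}V''(x_j-x_k)\quad(k\le m),\qquad \pa_k\fp_m=-\sum_{i\le m}V''(x_k-x_i)\quad(k>m).
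\]
By Assumption \eqref{ass:V}, the first expression is nonnegative, the second is nonpositive, and each is nondecreasing in $k$. Since $\pa/\pa\chi_k=\pa_{k+1}-\pa_k$, with $\pa_0=\pa_{N+1}=0$, we get $\pa\fp_m/\pa\chi_k\ge0$ for $k\ne m$. Thus $\fp$ is cooperative on its convex domain. It follows that
\begin{equation}\label{est:comparison}
\zeta-\eps\fp(\zeta)\le\zeta'-\eps\fp(\zeta')\quad\Longrightarrow\quad\zeta\le\zeta' .
\end{equation}
Indeed, let $\zeta_k-\zeta_k'$ attain its maximum $c$ at $k=m$. Then $\fp_m(\zeta)\le\fp_m(\zeta'+c)=\fp_m(\zeta')$, and so $c\le0$.

Suppose first that $V(a+)=\infty$. The infimum defining $\widetilde W_N^\eps(X)$ is then attained at a point $Y\in\cD_N$, which satisfies $Y=X-\eps\nabla W_N(Y)$ and $\nabla\widetilde W_N^\eps(X)=\nabla W_N(Y)$. Hence
\[
\zeta(\chi):=\chi+\eps\,\fp[\widetilde W_N^\eps](\chi)\qquad\text{solves}\qquad\zeta-\eps\fp(\zeta)=\chi .
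\]
In particular $\fp[\widetilde W_N^\eps]\ge0$. By \eqref{est:comparison} the map $\zeta(\cdot)$ is order preserving, so $\fp[\widetilde W_N^\eps]$ is cooperative. By convexity of $\fp$, the vector $\bar\zeta=\frac12(\zeta(\chi)+\zeta(\chi'))$ satisfies $\bar\zeta-\eps\fp(\bar\zeta)\ge\frac12(\chi+\chi')$. Thus $\bar\zeta\ge\zeta(\frac12(\chi+\chi'))$, and $\fp[\widetilde W_N^\eps]$ is convex.

Let $\fp'$ be the flux of the particles $m_1+1,\dots,m_2$ alone. It contains only some of the nonnegative terms in \eqref{eq:flux}. Hence $\zeta-\eps\fp'(\zeta)\ge\chi$ on $\{m_1,\dots,m_2\}$, and \eqref{est:comparison} for this subsystem gives Inequality \eqref{est:block} for the Moreau envelopes.

For general $V$, apply this to $V(r)+\eta(r-a)^{-2}$ and let $\eta\downarrow0$. The envelopes converge pointwise, and by convexity so do their gradients. Finally, all these properties are preserved by Gaussian averaging.
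\end{proof}

\begin{lem}\label{lem:heat}
Let $U\in\cC_N$ with $\nabla^2U\le K$, and let $h>0$. Then $U^h:=-\log(\gamma_h*e^{-U})$ belongs to $\cC_N$, and $\nabla^2U^h\le K/(1+hK)$. If $U$ depends on $q$ and $\fp[U]$ is jointly convex in $(\chi,q)$, then so is $\fp[U^h]$.
\end{lem}

\begin{proof}
Let $\pi_X$ be the probability measure proportional to $e^{-U(Y)-|X-Y|^2/(2h)}\dd Y$. Then
\[
\nabla U^h(X)=\int\nabla U\dd\pi_X,\qquad\nabla^2U^h(X)=h^{-1}-h^{-2}\operatorname{Cov}(\pi_X).
\]
The Cram\'er--Rao and Brascamp--Lieb \cite{BL} inequalities give $(K+h^{-1})^{-1}\le\operatorname{Cov}(\pi_X)\le h$. This proves $0\le\nabla^2U^h\le K/(1+hK)$.

Let $\chi$ determine $X$, and solve
\[
\mathrm d\zeta=\Big(\fp[U](\zeta)+\frac{\chi-\zeta}h\Big)\dd s+\sqrt2\dd\chi(w_s),\qquad\zeta(0)=0 .
\]
The configuration determined by $\zeta(s)$ is the Langevin diffusion of the uniformly log-concave measure $\pi_X$. Its law converges to $\pi_X$ in Wasserstein distance, so $\EE\,\fp[U](\zeta(s))\to\fp[U^h](\chi)$. Taking expectations in the equation, we find
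\[
\lim_{s\to\infty}\EE\,\zeta(s)=\chi+h\,\fp[U^h](\chi).
\]
By Lemma \ref{lem:flow} with $\lambda=(\chi,q)$, the left-hand side is order preserving in $\chi$ and jointly convex. This proves the remaining claims.
\end{proof}

\subsection{Proof of Proposition \ref{prop:diffusion}}
By Lemma \ref{lem:W} and Identity \eqref{eq:flux}, $U_q\in\cC_N$ and its flux is jointly convex in $(\chi,q)$. By Lemma \ref{lem:heat}, the map $U\mapsto U^h+hU_q$ preserves these properties. For $h\le1$ it also preserves the bound $\nabla^2U\le K:=2/\eps$, since $K^2/(1+hK)\ge1/\eps$. All of this therefore holds for
\[
-\log\big[(e^{-hU_q}e^{h\Delta/2})^ke^{-U_q}\big],\qquad k\ge1.
\]
Take $h=\tau/k$ and $k\to\infty$, and then normalize and let $\tau\to\infty$. By the Trotter formula and the spectral theorem, the functions in brackets converge in $L^2(\Sigma_N)$, first to a positive function and then to $e^{-S}$. Along subsequences, their logarithms converge almost everywhere. Convex functions that converge almost everywhere converge locally uniformly, and here their gradients converge as well. Hence $S\in\cC_N$, and $\fp[S]$ is jointly convex in $(\chi,q)$.

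The eigenvalue equation reads $\frac12(|\nabla S|^2-\Delta S)=U_q-\text{const}$. Interior elliptic estimates on unit balls give the polynomial bounds. Taking the gradient of the equation gives Part $(iii)$.

The vector $\chi(X_\tau)$ solves $\mathrm d\chi=\fp[S](\chi)\dd\tau+\mathrm d\chi(w_\tau)$. By Lemma \ref{lem:flow}, it is convex in $(X,q)$ and order preserving in $\chi(X)$. Increasing $x_N$ and decreasing $x_1$ by the same amount does not decrease any $\chi_k(X)$. This proves the first sentence of Part $(i)$. The second follows by differentiating \eqref{eq:sde} with respect to $X$, since $\nabla^2S$ is bounded.

The contraction in Part $(ii)$ follows from the convexity of $S$. For two independent solutions starting from $X$, It\^o's formula and convexity give $\EE|X_\tau-X_\tau'|^2\le2N\tau$, which is the variance bound.\qed

\section{The Equation of State}\label{sec:eos}

Let $G_n(q):=\inf\operatorname{spec}(H_n+qR_n)$, a concave function of $q>0$, and put $G_0:=0$. Dropping the nonnegative terms that couple two consecutive groups of particles gives $G_{n+k}\ge G_n+G_k$. Hence $G(q):=\lim_nG_n(q)/n$ exists and is concave. For some $c>0$ and all $\delta>0$,
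\begin{equation}\label{est:G}
qa+cq^{2/3}\le G(q)\le q(a+2\delta)+\frac{\pi^2}{2\delta^2}+\sum_{l\ge1}V(a+l\delta).
\end{equation}
For the upper bound, confine the $j$th particle to an interval of length $\delta$ starting at $j(a+2\delta)$. For the lower bound, use $|\nabla\psi|^2\ge\frac14\sum_m|(\pa_{m+1}-\pa_m)\psi|^2$, and bound the contribution of each gap by the lowest Dirichlet eigenvalue of $-\frac12\pa_r^2+qr$ on $(a,\infty)$.

\begin{prop}\label{prop:eos}
The function $G$ is continuously differentiable, and $G'$ is a convex, strictly decreasing bijection from $(0,\infty)$ onto $(a,\infty)$. For $v>a$ the limit \eqref{def:e} exists, and
\begin{equation}\label{eq:legendre}
e(v)=\sup_{q>0}\,(G(q)-qv).
\end{equation}
\end{prop}

We first show that states of almost minimal energy are macroscopically uniform.

\begin{lem}\label{lem:flat}
Let $G$ be differentiable at $q$, and let $v=G'(q)$. Consider normalized states on $\cD_n$, or on $\cD_n\cap\Sigma_n$, in which $\av{H_n+qR_n}\le nG(q)+o(n)$. Then
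\[
\av{\max_j|x_j-x_1-jv|}=o(n).
\]
\end{lem}

\begin{proof}
Let $0<s<q$ and $z=R_k-kv$. By differentiability, as $k\to\infty$,
\[
H_k+qR_k\ge G_k(q\mp s)\pm sR_k\ge kG(q)\pm sz-ks\,\omega(s)-o(k),
\]
where $\omega(s)\to0$ as $s\to0$. Choose smooth functions $\theta_\pm(z)$, supported in $\{\pm z\ge-1\}$, with $\theta_+^2+\theta_-^2=1$. The IMS localization error is bounded, so
\[
H_k+qR_k\ge kG(q)+s|z|-ks\,\omega(s)-o(k).
\]
Apply this to the first $k=\lfloor yn\rfloor$ particles, where $0<y\le1$, and bound the rest below by $G_{n-k}(q)$. Letting $n\to\infty$ and then $s\to0$ gives $\av{|x_k-x_1-kv|}=o(n)$. Since the $x_j$ are ordered, a fine finite grid of values of $y$ controls the maximum.
\end{proof}

Let $\mu_{n,q}$ be the law of $X$ in the ground state of $H_n+qR_n$ on $\cD_n\cap\Sigma_n$. This ground state is unique because the domain is connected. If $v=G'(q)$ exists, Lemma \ref{lem:flat} gives
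\begin{equation}\label{est:parabola}
\int|X|\dd\mu_{n,q}\le Cn^{3/2},\qquad\int\max_m\big|\chi_m-\tfrac v2m(n-m)\big|\dd\mu_{n,q}=o(n^2).
\end{equation}

\begin{lem}\label{lem:eps}
Fix $n$ and $q$. As $\eps\to0$, $\mu^\eps_{n,q}\to\mu_{n,q}$ in the $1$-Wasserstein distance. For $\psi\in L^2(\cD_n)$, extended by zero, $e^{-it(-\Delta/2+W_n^\eps)}\psi\to e^{-itH_n}\psi$ in $L^2(\R^n)$, locally uniformly in $t$.
\end{lem}

\begin{proof}
The forms of $-\frac12\Delta+\widetilde W_n^\eps$ increase to the form of $H_n$. By the monotone convergence theorem for forms \cite{Si} and Estimate \eqref{est:mollify}, the resolvents of $-\frac12\Delta+W_n^\eps$ converge strongly to the resolvent of $H_n$, extended by zero. This implies the second claim.

The regularized ground states have bounded energy, so they are bounded in $H^1(\Sigma_n)$ and tight. By monotonicity and lower semicontinuity, every $L^2$ limit point minimizes the limiting form. Hence $\mu^\eps_{n,q}\to\mu_{n,q}$ in total variation. A tight family of log-concave measures has uniform exponential tails \cite{Bo}, which gives the first claim.
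\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eos}]
Fix $n$ and $\eps$. As $\tau\to\infty$, $g_{\tau,m}$ converges in $L^2(\mu^\eps_{n,q})$ to the constant $\int\chi_m\dd\mu^\eps_{n,q}$. By Proposition \ref{prop:diffusion}$(ii)$ the functions $g_{\tau,m}$ are uniformly Lipschitz, so the convergence also holds at $X=0$. By Proposition \ref{prop:diffusion}$(i)$, the constant is convex in $q$. By Lemma \ref{lem:eps}, so is $\int\chi_m\dd\mu_{n,q}$.

Take $m=\lfloor n/2\rfloor$ and use Estimate \eqref{est:parabola}. We find that $G'$ is convex on the set where it exists, whose complement is countable. Thus the monotone function $G'$ has no jumps, and $G\in C^1$. Estimate \eqref{est:G} gives $G(0+)=0$, $G'(0+)=\infty$, $G'(\infty)=a$ and $G'>a$. A convex nonincreasing function that does not attain its infimum is strictly decreasing.

Let $\tilde e$ denote the right-hand side of \eqref{eq:legendre}, which is continuous on $(a,\infty)$. In the box we have $R_N\le Nv$, so $E_N^{\rm box}(v)\ge G_N(q)-qNv$. Hence $\liminf_N E_N^{\rm box}(v)/N\ge\tilde e(v)$.

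Conversely, let $v'=G'(q')=v-2\delta>a$, and let $\Omega$ be the translation invariant ground state of $H_N+q'R_N$. Put
\[
\psi=\Omega\;\theta(R_N/N)\,\vartheta(x_1/N),
\]
where $\theta\in C_c^\infty((v'-\delta,v'+\delta))$ equals one near $v'$, and $0\ne\vartheta\in C_c^\infty((0,\delta))$. This function is supported in the box. By Lemma \ref{lem:flat}, $R_N/N\to v'$ in probability, under $\mu_{N,q'}$ and hence in the state $\psi$. The ground state representation gives
\[
\av{\psi,(H_N+q'R_N-G_N(q'))\psi}=\tfrac12\int\Omega^2|\nabla(\theta\vartheta)|^2=O(N^{-2})\|\psi\|_{L^2}^2 .
\]
Therefore $\limsup_NE_N^{\rm box}(v)/N\le G(q')-q'v'=\tilde e(v')$. Now let $\delta\to0$.
\end{proof}

By Legendre duality, $P=(G')^{-1}$. We use \eqref{eq:legendre} to define $e$ on all of $\R$. Then $e$ is nonnegative and lower semicontinuous, and $e(v)=\infty$ for $v\le a$. Estimate \eqref{est:G} with $a+2\delta=v$ gives $e(v)\le C/v$ for large $v$. Since $e$ and $P$ are convex, it follows that
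\begin{equation}\label{est:decay}
e(v)=O(v^{-1}),\qquad P(v)=O(v^{-2}),\qquad P'(v)=O(v^{-3})\qquad(v\to\infty).
\end{equation}

\section{Bounds on the Pressure}\label{sec:pressure}

\subsection{The two-time observable}
In this section we assume \eqref{ass:bounded}. For bounded Lipschitz $F$, the continuity equation reads
\begin{equation}\label{eq:continuity}
\frac{\mathrm d}{\mathrm dt}\av F_t=N\int\nabla F\cdot\operatorname{Im}(\overline{\psi_{N,t}}\nabla\psi_{N,t})\dd X .
\end{equation}
By truncation and conservation of energy, it extends to quadratic polynomials and gives
\begin{equation}\label{est:apriori}
\pa_t\xi_N=u_N,\qquad\av{\|u_X\|^2}_t\le C,\qquad\av{\|\xi_X\|^2}_t\le C(1+t)^2 .
\end{equation}
The same bounds hold for $\psi^\eps_{N,t}:=e^{-iNt(-\Delta/2+W_N^\eps)}\psi_N^\init$, uniformly in $\eps$.

Fix a rational $q>0$, on which constants may depend, and enumerate the positive rationals. By Lemma \ref{lem:eps} we can choose $\eps=\eps_N$ so small that
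\begin{enumerate}[(a)]
\item $\|\psi^\eps_{N,t}-\psi_{N,t}\|_{L^2}\le1/N$ for $0\le t\le N$;
\item the $1$-Wasserstein distance between $\mu^\eps_{n,q'}$ and $\mu_{n,q'}$ is at most one, for $2\le n\le N$ and for the first $N$ rationals $q'$.
\end{enumerate}
With this choice define, for $\tau,y\in[0,1]$,
\[
\Gamma_N(\tau,y;X):=\EE\int_y^1\xi_{X_{N\tau}}(y')\dd y' .
\]
This is the linear interpolation in $y$ of the values $N^{-2}g_{N\tau,m}(X)$ at $y=m/N$. Compare $X_{N\tau}$ with a solution of \eqref{eq:sde} started from $\mu^\eps_{N,q}$. Proposition \ref{prop:diffusion}$(ii)$, Estimate \eqref{est:parabola} and (b) give $\EE\|\xi_{X_{N\tau}}\|\le\|\xi_X\|+C$. Consequently, for all $X\in\R^N$,
\begin{equation}\label{est:Gamma}
|\Gamma_N|\le\|\pa_y\Gamma_N(\tau,\cdot\,;X)\|\le\|\xi_X\|+C,\qquad\pa_\tau^2\Gamma_N\le q .
\end{equation}
The last bound follows from Identity \eqref{eq:newton} and $\fp[W_N^\eps]\ge0$.

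This section proves the following two propositions.

\begin{prop}\label{prop:subharmonic}
For every $N$ and $y$, in the sense of distributions,
\[
(\pa_t^2+\pa_\tau^2)\int\Gamma_N(\tau,y;X)\,|\psi^\eps_{N,t}(X)|^2\dd X\ \ge\ 0 .
\]
\end{prop}

\begin{prop}\label{prop:imaginary}\leavevmode
\begin{enumerate}[$(i)$]
\item For every $\eta>0$ there is $C_\eta$ such that, for all large $N$, all $X\in\cD_N$ and all $\tau,y\in[0,1]$,
\[
|\Gamma_N(\tau,y;X)-\Gamma_N(0,y;X)|\le\eta+C_\eta\tau(1+\|\xi_X\|).
\]
\item Let $\alpha-\beta s$ be a supporting line of $P$, let $0\le\phi\in C_c^\infty((0,1)^2)$, and let $L<\infty$. Then
\[
\limsup_{N\to\infty}\ \sup_{\|\xi_X\|\le L}\ \iint\Gamma_N\,(\pa_\tau^2\phi+\beta\pa_y^2\phi)\dd\tau\dd y\le(q-\alpha)\iint\phi\dd\tau\dd y .
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:subharmonic}}
Both times are rescaled by the same factor, so we may work in microscopic units. Let $i\pa_t\psi=(-\frac12\Delta+W_N^\eps)\psi$, and suppose first that $\psi(0)$ is a Schwartz function. This property persists, because the derivatives of $W_N^\eps$ of order at least two are bounded \cite{Fu}. For real smooth $g$ with polynomially bounded derivatives, we have the virial identity
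\begin{equation}\label{eq:virial}
\pa_t^2\int g|\psi|^2=\int\sum_{j,k}\pa_j\pa_kg\;\overline{\pa_j\psi}\,\pa_k\psi-\int\big(\tfrac14\Delta^2g+\nabla W_N^\eps\cdot\nabla g\big)|\psi|^2 .
\end{equation}
Put $b=-\nabla S$, $D_j=\pa_j-b_j$ and
\[
\mathcal Rg:=b\cdot\nabla\Delta g+\sum_{j,k}(\pa_jb_k+b_jb_k)\,\pa_j\pa_kg .
\]
One integration by parts gives
\[
\int\sum_{j,k}\pa_j\pa_kg\;\overline{D_j\psi}\,D_k\psi=\int\sum_{j,k}\pa_j\pa_kg\;\overline{\pa_j\psi}\,\pa_k\psi+\int(\mathcal Rg)|\psi|^2 .
\]
On the other hand, expanding $\cL^2$ and using $\cL b=\nabla U_q$ gives
\[
\cL^2g=\tfrac14\Delta^2g+\mathcal Rg+\nabla U_q\cdot\nabla g .
\]
Since $U_q-W_N^\eps=q(x_N-x_1)$, Identity \eqref{eq:virial} becomes
\begin{equation}\label{eq:key}
\pa_t^2\int g|\psi|^2+\int(\cL^2g)|\psi|^2=\int\sum_{j,k}\pa_j\pa_kg\;\overline{D_j\psi}\,D_k\psi+q\int(\pa_Ng-\pa_1g)|\psi|^2 .
\end{equation}
Now take $g=g_{\tau,m}$. By Proposition \ref{prop:diffusion}$(i)$, $\cL^2g=\pa_\tau^2g$, and both terms on the right are nonnegative.

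For general data, approximate $\psi(0)$ in $H^1\cap L^2(|X|^2\dd X)$ by Schwartz functions. The solutions converge in $L^2$ with locally bounded second moments. Since $g_{\tau,m}$ grows at most linearly, the inequality passes to the limit.\qed

\subsection{Comparison with ground states of subsystems}
Fix $0\le y_1<y_2\le1$ and a rational $q'=P(v')$. Put $m_i=\lfloor Ny_i\rfloor$ and $I=\{m_1,\dots,m_2\}$. Let $(x'_j(\tau))_{m_1<j\le m_2}$ be the ground state diffusion of $m_2-m_1$ particles with parameters $\eps$ and $q'$. We drive it by the same Brownian motions $w_j$ as $X_\tau$, and start it from $\mu^\eps_{m_2-m_1,q'}$, independently of $w$. For $m\in I$ set
\[
\chi_m'(\tau):=\sum_{m<j\le m_2}x_j'(\tau)+\sum_{j>m_2}w_j(\tau).
\]
Let $\ell(\tau,y)$ be affine in each variable separately, and define
\begin{align*}
z_m(\tau)&:=N^{-2}\big(\chi_m(X_{N\tau})-\chi_m'(N\tau)\big)-\ell(\tau,m/N),\\
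Z_N(\tau,y)&:=\Gamma_N(\tau,y;X)-\tfrac{v'}2(y-y_1)(y_2-y)-\ell(\tau,y).
\end{align*}
By Proposition \ref{prop:diffusion}$(ii)$, $\EE\max_m|\chi_m(X_{N\tau})-\EE\chi_m(X_{N\tau})|\le N^{3/2}$. The center of mass of the subsystem and the sum of the $w_j$ contribute $O(N)$ to $\chi'_m(N\tau)$ in expectation. Hence Estimate \eqref{est:parabola} and (b) give
\begin{equation}\label{est:zZ}
\EE\max_{m\in I}|z_m(\tau)-Z_N(\tau,m/N)|\longrightarrow0,
\end{equation}
uniformly in $X$, $\ell$ and $\tau\in[0,1]$.

\begin{lem}\label{lem:maximum}
In the sense of distributions,
\begin{equation}\label{est:min}
\frac{\mathrm d^2}{\mathrm d\tau^2}\,\EE\min_Iz\ \le\ q-q'\,\PP\Big(\min_Iz<\min(z_{m_1},z_{m_2})\Big).
\end{equation}
If $y_1=0$ and $y_2=1$, then also
\begin{equation}\label{est:max}
\frac{\mathrm d^2}{\mathrm d\tau^2}\,\EE\max_Iz\ \ge\ -q' .
\end{equation}
\end{lem}

\begin{proof}
The Brownian terms in $z_m$ cancel, so $z$ is continuously differentiable in $\tau$. Let $\fp_m$ be the flux of $W_N^\eps$ at $X_{N\tau}$, and let $\fp_m'$ be the corresponding flux of the subsystem at $x'(N\tau)$. By Identity \eqref{eq:newton}, $\dot z_m$ is a semimartingale with drift
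\[
d_m=\begin{cases}q-q'-\fp_m+\fp_m' & \text{if }m_1<m<m_2,\\ q\mathbf 1_{0<m<N}-\fp_m&\text{if }m\in\{m_1,m_2\}.\end{cases}
\]
At the two endpoints, $d_m\le q$. Suppose that $z$ attains its minimum at an interior index $m$. Then, on $I$, $\chi(X_{N\tau})$ lies above the sum of $\chi'(N\tau)$ and an affine sequence, with equality at $m$. By Inequality \eqref{est:block} and the cooperativity of the flux of the subsystem, $\fp_m\ge\fp_m'$. Hence $d_m\le q-q'$.

The function $\Theta_\lambda(z)=-\lambda^{-1}\log\sum_{m\in I}e^{-\lambda z_m}$ is concave. All the processes have finite moments of every order, so It\^o's formula gives
\[
\frac{\mathrm d^2}{\mathrm d\tau^2}\EE\,\Theta_\lambda(z)=\EE\big[\nabla^2\Theta_\lambda(z)(\dot z,\dot z)+\nabla\Theta_\lambda(z)\cdot d\big]\le\EE\big[\nabla\Theta_\lambda(z)\cdot d\big].
\]
As $\lambda\to\infty$, $\Theta_\lambda$ tends uniformly to the minimum, and $\nabla\Theta_\lambda$ tends to the uniform distribution on the minimizing indices. Dominated convergence gives Inequality \eqref{est:min}.

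If $I=\{0,\dots,N\}$, then $d_0=d_N=0$, and cooperativity gives $d_m\ge q-q'$ at an interior maximum. The same argument applied to $-z$ gives Inequality \eqref{est:max}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:imaginary}}
We start with Part $(i)$. By \eqref{est:Gamma}, $\Gamma_N-q\tau^2/2$ is concave in $\tau$ and bounded by $\|\xi_X\|+C$. This gives $\Gamma_N(\tau,y)-\Gamma_N(0,y)\ge-C\tau(1+\|\xi_X\|)$.

For the upper bound, take $y_1=0$, $y_2=1$ and a rational $q'=P(v')$ with $v'-a<\eta$. Since $X\in\cD_N$, the sequence $\chi_m(X)+am^2/2$ is concave. For each grid point $y_0$ we can therefore choose an affine function $\ell(y)$ such that, on the grid,
\[
Z_N(0,y_0)=0,\qquad Z_N(0,y)\le\tfrac12(v'-a)(y-y_0)^2\le\eta/2 .
\]
By \eqref{est:Gamma}, $Z_N(1,y)\le\eta/2+2\|\xi_X\|+C$. By Inequality \eqref{est:max}, the function $\EE\max_Iz+q'\tau^2/2$ is convex on $[0,1]$. Together with \eqref{est:zZ}, this gives
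\[
\Gamma_N(\tau,y_0)-\Gamma_N(0,y_0)=Z_N(\tau,y_0)\le\eta/2+\tau(2\|\xi_X\|+C+q')+o(1),
\]
uniformly in $X$, $y_0$ and $\tau$. Part $(i)$ follows by interpolation in $y_0$.

For Part $(ii)$, take any configurations $X^N$ with $\|\xi_{X^N}\|\le L$. By \eqref{est:Gamma}, the functions $\Gamma_N(\cdot,\cdot\,;X^N)$ are bounded, uniformly H\"older continuous in $y$, and uniformly semiconcave in $\tau$. Every subsequence thus has a further subsequence that converges locally uniformly on $(0,1)^2$. It suffices to show that any such limit $\Gamma$ satisfies
\begin{equation}\label{est:super}
\pa_\tau^2\Gamma+\beta\,\pa_y^2\Gamma\le q-\alpha
\end{equation}
in the sense of distributions. Since $\beta>0$, the operator is the Laplacian up to a rescaling of $y$. Viscosity supersolutions are therefore distributional supersolutions (see, e.g., \cite{Is}), and we prove \eqref{est:super} in the viscosity sense.

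Suppose that it fails. Then there is a quadratic polynomial $Q$ such that $\Gamma-Q$ has a strict local minimum at some point $(\tau_0,y_0)$, while $\pa_\tau^2Q+\alpha+\beta\pa_y^2Q>q$. Put $v_1=-\pa_y^2Q$. We can choose $v'>\max(v_1,a)$ such that $q'=P(v')$ is rational and
\[
\pa_\tau^2Q+q'>q .
\]
If $v_1>a$, this follows from $P(v_1)\ge\alpha-\beta v_1$ and continuity. If $v_1\le a$, it follows from $P(a+)=\infty$. Subtract $\frac12(v'-v_1)(y-y_0)^2$ from $Q$, which preserves the strict local minimum. For a small interval $[y_1,y_2]$ centered at $y_0$, we can then write
\[
Q=\tfrac12(\pa_\tau^2Q)\,\tau^2+\tfrac{v'}2(y-y_1)(y_2-y)+\ell(\tau,y),
\]
with $\ell$ affine in each variable.

Let $M(\tau)=\min_{[y_1,y_2]}(\Gamma-Q)(\tau,\cdot)$. This function has a local minimum at $\tau_0$. For $\tau$ near $\tau_0$, it lies below the values of $\Gamma-Q$ at $y_1$ and $y_2$ by a fixed positive amount. By \eqref{est:zZ}, the probability in Inequality \eqref{est:min} tends to one for these $\tau$. Passing to the limit in that inequality gives
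\[
M''\le q-q'-\pa_\tau^2Q<0\qquad\text{near }\tau_0 .
\]
A strictly concave function has no interior local minimum. This contradiction proves \eqref{est:super}.\qed

\section{Uniqueness of Expanding Flows}\label{sec:unique}

We now show that a lower bound on the pressure determines the flow. Only the convexity of $P$ is available, so we avoid any use of higher regularity.

\begin{prop}\label{prop:unique}
Let $\bar\xi$ be an expanding flow on $[0,T)$ with admissible data $(\xi_0,u_0)$. Let $\xi\in\mathrm{Lip}([0,T);L^2(0,1))$ be nondecreasing in $y$, with $\xi(0)=\xi_0$. Assume that
\begin{enumerate}[$(a)$]
\item Inequality \eqref{est:pressure} holds for all supporting lines of $P$;
\item for a.e.\ $t$ we have $\int_y^1u(t)\ge\int_y^1u_0$ for all $y$, with equality at $y=0$;
\item $\cE(t)\le\cE_0$ for a.e.\ $t$.
\end{enumerate}
Then $\xi=\bar\xi$, and the energy of $\bar\xi$ equals $\cE_0$ for all $t\in[0,T)$.
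\end{prop}

\begin{proof}
Quantities associated with $\bar\xi$ carry a bar, and $\bar p=P(\bar v)$. A prime on a monotone function of $y$ denotes its almost everywhere derivative. If $0\le\zeta\in H_0^1(0,1)$ and $Y\in L^2(0,1)$ is nondecreasing, then
\begin{equation}\label{est:parts}
-\int_0^1Y\,\pa_y\zeta\ \ge\ \int_0^1Y'\zeta ,
\end{equation}
with equality if $Y$ is locally absolutely continuous. To see this, replace $\zeta$ by the compactly supported function $(\zeta-\eta)_+$ and let $\eta\downarrow0$.

For $t\ge s$ the function $\bar\xi(t)-\bar\xi(s)$ is nondecreasing, so
\begin{equation}\label{est:monotone}
0\le(\bar v(t)-\bar v(s))\dd y\le\pa_y(\bar\xi(t)-\bar\xi(s))
\end{equation}
as measures. In particular $\bar v$ is continuous in time with values in $L^1_{\rm loc}(0,1)$. Put
\[
\Lambda(s):=sP(s)+2e(s).
\]
By \eqref{est:decay}, $e$ and $\Lambda$ are bounded on $[v_*,\infty)$. Hence $\bar\cE$ and $\int\Lambda(\bar v)$ are continuous in time.

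Let the subscript $h$ denote averaging over the times $t+s$, with a smooth probability density in $s$ that is compactly supported in $(0,h)$. By $(b)$ and (E2), $p_h$ and $\bar p_h$ are smooth in $t\in[0,T-h)$ with values in $H_0^1(0,1)$, and
\[
\pa_tu_h=-\pa_yp_h,\qquad\pa_t\bar u_h=-\pa_y\bar p_h .
\]
By \eqref{est:monotone} we have $\pa_t\bar p_h\le0$ and $\bar u_h'\ge\pa_t\bar v_h$. Also $\xi_h'\ge v_h$. By $(a)$, for a.e.\ $y$,
\begin{equation}\label{est:ph}
p_h\ge P(s)+P'(s)(\xi_h'-s)\qquad\text{whenever $P'(s)$ exists.}
\end{equation}
Letting $s\to\infty$ shows that $p_h\ge0$. Define
\[
F_h(t):=\int_0^1\big(\xi_h\,\pa_t\bar u_h-u_h\bar u_h-\Lambda(\bar v)_h\big)\dd y .
\]

\smallskip\noindent\emph{Monotonicity of $F_h$.}
Apply Inequality \eqref{est:parts} with $\zeta=-\pa_t\bar p_h$ and with $\zeta=p_h$. This gives
\begin{align*}
\frac{\mathrm dF_h}{\mathrm dt}&=\int\big(-\xi_h\,\pa_y\pa_t\bar p_h+\bar u_h\,\pa_yp_h-\pa_t\Lambda(\bar v)_h\big)\\
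&\le\int\big(\xi_h'\,\pa_t\bar p_h-p_h\,\pa_t\bar v_h-\pa_t\Lambda(\bar v)_h\big).
\end{align*}
Fix $(t,y)$ and let $K(s)=\xi_h'(t,y)P(s)-p_h(t,y)s-\Lambda(s)$. Since $\Lambda'=sP'-P$, Inequality \eqref{est:ph} says that $K$ is nonincreasing. Hence $t'\mapsto K(\bar v(t',y))$ is nonincreasing. The last integrand is the derivative at $t'=t$ of the time average of this function. Therefore $F_h(t)\le F_h(0)$.

\smallskip\noindent\emph{The value at time zero.}
We have $\|\xi_h(0)-\xi_0\|=O(h)$. Since $\bar u$ is continuous in $L^2$, we also have $\|\pa_t\bar u_h(0)\|=o(1/h)$. The equality case of \eqref{est:parts} and $\bar p_h\le P(v_0)$ give
\[
\int\xi_h(0)\,\pa_t\bar u_h(0)=\int v_0\,\bar p_h(0)+o(1)\le\int v_0P(v_0)+o(1).
\]
The function $u_0$ is nondecreasing. By $(b)$, we may use \eqref{est:parts} with $Y=u_0$ and $\zeta=\int_y^1(u_h(0)-u_0)$, which gives $\int u_h(0)u_0\ge\|u_0\|^2$. Finally, $\bar u_h(0)\to u_0$ in $L^2$ and $\int\Lambda(\bar v)_h(0)\to\int\Lambda(v_0)$. Altogether,
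\[
\limsup_{h\to0}F_h(0)\le-2\cE_0 .
\]

\smallskip\noindent\emph{The value at time $t$.}
By \eqref{est:parts}, $\int\xi_h\pa_t\bar u_h\ge\int v_h\bar p_h$. The convexity of $e$ gives, for any two times,
\[
e(v(t_1))+v(t_1)\,\bar p(t_2)\ge\Lambda(\bar v(t_2))-e(\bar v(t_2)).
\]
Average in $t_1$ and $t_2$ separately, and apply Jensen's inequality to the kinetic energies. We obtain
\[
F_h(t)\ge\tfrac12\|u_h(t)-\bar u_h(t)\|^2-\cE_h(t)-\bar\cE_h(t).
\]

Combining the three steps, we find that
\[
\tfrac12\|u_h-\bar u_h\|^2+(\cE_0-\cE_h)+(\cE_0-\bar\cE_h)\le o(1)
\]
as $h\to0$, uniformly in $t$. Each term is nonnegative by $(c)$ and (E3). Hence $u=\bar u$ and $\bar\cE\equiv\cE_0$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:eos}]
This follows from Proposition \ref{prop:eos}. Indeed $P=(G')^{-1}$, and the inverse of a convex decreasing bijection is convex and decreasing.
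\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
The compactness statement follows from \eqref{est:apriori}. Fix a rational $q>0$ and put
\[
A_N(t,\tau,y):=\av{\Gamma_N(\tau,y;\cdot)}_t,\qquad\text{so that}\qquad A_N(t,0,y)=\int_y^1\xi_N(t).
\]
Let $0\le\phi\in C_c^\infty((0,\infty)\times(0,1))$ be a function of $(t,y)$. Let $\omega(\tau)$ be a smooth probability density with compact support in $(0,\sigma)$, where $\sigma<1$.

By \eqref{est:apriori}, \eqref{est:Gamma} and the choice of $\eps_N$, replacing $\psi_{N,t}$ by $\psi_{N,t}^\eps$ changes $A_N$ by $O(1/N)$, locally uniformly in $t$. Hence Proposition \ref{prop:subharmonic} gives
\[
\iiint A_N\,(\omega\,\pa_t^2\phi+\omega''\phi)\ge-o(1).
\]
For each $t$, apply Proposition \ref{prop:imaginary}$(ii)$ to $\omega(\tau)\phi(t,y)$ and average over $X$. Configurations with $\|\xi_X\|>L$ contribute $O(1/L)$, by \eqref{est:apriori} and \eqref{est:Gamma}. Letting $L\to\infty$ and using Fatou's lemma in $t$, we get
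\[
\iiint A_N\,(\omega''\phi+\beta\omega\,\pa_y^2\phi)\le(q-\alpha)\iint\phi+o(1).
\]
Subtracting the two inequalities yields
\[
\liminf_{N\to\infty}\iiint A_N\,\omega\,(\pa_t^2\phi-\beta\pa_y^2\phi)\ge(\alpha-q)\iint\phi .
\]
By Proposition \ref{prop:imaginary}$(i)$, we may replace $A_N(t,\tau,y)$ by $A_N(t,0,y)$ at the cost of an error $C_\phi(\eta+C_\eta\sigma)$. Let $N\to\infty$, $\sigma\to0$, $\eta\to0$ and $q\to0$, in this order. Since $\pa_y^2\int_y^1\xi=-\pa_y\xi$, we obtain Inequality \eqref{est:pressure}.

As the point of contact of the supporting line tends to infinity, $\alpha$ and $\beta$ tend to zero. Hence $p$ is a nonnegative measure. Taking absolutely continuous parts in \eqref{est:pressure} for a countable dense family of lines gives $p\ge P(v)\dd t\dd y$.
\end{proof}

For Theorem \ref{thm:main} we need a local lower bound on the energy. For an interval $I\subset(0,1]$ and a real function $f$ in the form domain, let
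\[
\fh_I(f):=\frac1N\int\Big(\frac12\sum_{j\in NI}|\pa_jf|^2+\sum_{i<j,\ i,j\in NI}V(x_j-x_i)f^2\Big)\dd X .
\]
Since $|\pa_j\psi|^2=|\pa_j|\psi||^2+|\operatorname{Im}(\pa_j\psi/\psi)|^2|\psi|^2$ almost everywhere, conservation of energy reads
\begin{equation}\label{eq:split}
\tfrac1N\av{\psi_N^\init,H_N\psi_N^\init}=\tfrac12\av{\|u_X\|^2}_t+\fh_{(0,1]}(|\psi_{N,t}|).
\end{equation}

\begin{lem}\label{lem:lsc}
Let $f_N$ be real and normalized, with $\int\xi_Xf_N^2\dd X\rightharpoonup\xi$ in $L^2(0,1)$. Then, for every interval $I$,
\[
\liminf_{N\to\infty}\fh_I(f_N)\ge\int_Ie(\xi')\dd y .
\]
\end{lem}

\begin{proof}
The mean profiles are monotone, so they converge at the continuity points of $\xi$. Let $y_1<y_2$ be two such points and $I'=(y_1,y_2]$. Apply $H_n\ge G_n(q)-qR_n$ to the particles with labels in $NI'$, let $N\to\infty$, and optimize in $q$. By \eqref{eq:legendre},
\[
\liminf_{N\to\infty}\fh_{I'}(f_N)\ge|I'|\;e\Big(\frac{\xi(y_2)-\xi(y_1)}{y_2-y_1}\Big).
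\]
The functional $\fh_I$ is nonnegative and superadditive in $I$. Sum over a partition of an inner subinterval of $I$, refine and enlarge it, and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Denote the expanding flow by $\bar\xi$.

\smallskip\noindent\emph{The mean profiles.}
For the regularized dynamics, Ehrenfest's theorem and $\fp[W_N^\eps]\ge0$ show that the expectation of $\chi_m$ is convex in time, and affine for $m=0$. Let $\eps\to0$ at fixed $N$, using Lemma \ref{lem:eps} and \eqref{est:apriori}. We find that $t\mapsto\int_y^1\xi_N(t)$ is convex, and affine for $y=0$.

Let $\xi$ be any limit point as in Theorem \ref{thm:pressure}. Derivatives of convex functions converge wherever the limit is differentiable. Hence $u_N(t)\rightharpoonup u(t)$ at every $t>0$ at which $\xi$ is differentiable in $L^2$, which is almost every $t$. Condition $(b)$ of Proposition \ref{prop:unique} follows from convexity and $u_N(0)\rightharpoonup u_0$. Condition $(c)$ follows from \eqref{ass:data}, Identity \eqref{eq:split}, Lemma \ref{lem:lsc} and Jensen's inequality. Condition $(a)$ is Theorem \ref{thm:pressure}. Thus $\xi=\bar\xi$ on $[0,T)$, and its energy is $\cE_0$. The limit is unique and $C^1$ in time, so the whole sequence satisfies
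\[
\xi_N(t)\rightharpoonup\xi(t),\qquad u_N(t)\rightharpoonup u(t)\qquad\text{for all }t\in[0,T).
\]

\smallskip\noindent\emph{Strong convergence.}
Expanding the square in Identity \eqref{eq:split} and using $\cE(t)=\cE_0$, we get
\[
\tfrac12\av{\|u_X-u(t)\|^2}_t+\fh_{(0,1]}(|\psi_{N,t}|)\longrightarrow\int_0^1e(v(t))\dd y .
\]
By Lemma \ref{lem:lsc}, it follows that
\begin{equation}\label{eq:strong}
\av{\|u_X-u(t)\|^2}_t\to0,\qquad\fh_{(0,1]}(|\psi_{N,t}|)\to\int_0^1e(v(t))\dd y .
\end{equation}
Let $r_N(t)^2=\av{\|\xi_X-\xi(t)\|^2}_t$. By Equation \eqref{eq:continuity}, the derivative of $r_N^2$ is $2\av{\int(\xi_X-\xi)(u_X-u)\dd y}_t$. Hence, by bounded convergence,
\[
r_N(t)\le r_N(0)+\int_0^t\av{\|u_X-u(s)\|^2}_s^{1/2}\dd s\longrightarrow0 .
\]
This proves Part $(i)$.

\smallskip\noindent\emph{The densities.}
Fix $t$. Part $(i)$ implies
\[
\av{\int_0^1\varphi(\xi_X)\,u_X^k\dd y}_t\longrightarrow\int_0^1\varphi(\xi)\,u^k\dd y,\qquad k=0,1,2 .
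\]
The cases $k=0,1$ are the claims for $\rho_{N,t}$ and $J_{N,t}$. It remains to treat
\[
E_N^{\rm int}[\varphi]:=E_{N,t}[\varphi]-\tfrac12\av{\int_0^1\varphi(\xi_X)\,u_X^2\dd y}_t ,
\]
which is the energy density of the state $|\psi_{N,t}|$. We may assume that $0\le\varphi\le1$.

Choose $\delta_N\to0$ with $\delta_N\ge1/N$ and $r_N(t)/\delta_N\to0$. Let $0\le\theta\le1$ be a smooth cutoff that equals one on $[0,1]$ and vanishes on $[2,\infty)$. Put $\theta_N(X)=\theta(\|\xi_X-\xi\|/\delta_N)$ and $f_N=\theta_N|\psi_{N,t}|$. Then $\|f_N\|_{L^2}\to1$ and $|\nabla\theta_N|\le CN^{-1/2}$. Thus $E_N^{\rm int}[\varphi]$ is at least the corresponding quantity for $f_N$, up to $o(1)$. By monotonicity, $\xi_X(y)\to\xi(y)$ at each continuity point of $\xi$, uniformly on the support of $f_N$. For continuity points $y_0<\dots<y_n$, Lemma \ref{lem:lsc} therefore gives
\[
\liminf_{N\to\infty}E_N^{\rm int}[\varphi]\ge\sum_{i=1}^n\Big(\min_{[\xi(y_{i-1}),\xi(y_i)]}\varphi\Big)\int_{y_{i-1}}^{y_i}e(v)\dd y .
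\]
Refining the partition gives the lower bound $\int_0^1\varphi(\xi)e(v)\dd y$. The same bound for $1-\varphi$, together with \eqref{eq:strong}, gives the matching upper bound. This proves Part $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We first check \eqref{ass:data} for the ground state in the box $(0,Nv_0)$. It is real up to a constant phase, so $u_N(0)=0$. Its energy per particle tends to $e(v_0)$. Since $R_N\le Nv_0$, it satisfies the hypothesis of Lemma \ref{lem:flat} with $q=P(v_0)$. Moreover $0\le x_1\le Nv_0-R_N$. Hence $\av{\max_j|x_j-jv_0|}_0=o(N)$, and the first condition in \eqref{ass:data} follows because $\xi_X$ is bounded.

Part $(i)$ is deduced from this in Appendix \ref{app:data}. The existence statement in Part $(ii)$ is proved in Appendix \ref{app:flows}, and uniqueness follows from Part $(i)$ and Theorem \ref{thm:main}. Constant data satisfy the hypothesis of Part $(ii)$, so Part $(iii)$ follows from Theorem \ref{thm:main}.
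\end{proof}

\appendix

\section{Construction of the Initial States}\label{app:data}

We prove Theorem \ref{thm:global}$(i)$. By a diagonal argument we may assume that $\xi_0$ is bounded. Indeed, continuing $\xi_0$ with slope $v_*$ outside $[\eta,1-\eta]$ changes it by $o(1)$ in $L^2$, and changes $\cE_0$ by $O(\eta)$.

Divide $(0,1)$ into $K$ equal intervals. Let $v_k+\delta$ and $u_k$ be the averages of $v_0$ and $u_0$ over the $k$th interval, where $0<\delta<v_*-a$. Divide the particles into consecutive groups of sizes $n_k=N/K+O(1)$. Put the $k$th group in the ground state of the box of length $n_kv_k$ with left endpoint $N\xi_0((k-1)/K)$, multiplied by $\exp(iu_k\sum_jx_j)$. Let $\psi_N^\init$ be the product of these states.

For large $N$ the boxes are at distance at least $\delta N/(2K)$ from each other. The interaction between different groups is thus at most $N^2V(\delta N/(2K))=o(N)$. Each box ground state satisfies \eqref{ass:data}, as shown in Section \ref{sec:proofs}. As $N\to\infty$, the profiles therefore converge, in the sense of \eqref{ass:data}, to the corresponding piecewise affine and piecewise constant functions. The energy per particle tends to $K^{-1}\sum_k(\frac12u_k^2+e(v_k))$. As $\delta\to0$ and $K\to\infty$, these limits converge to $\xi_0$, $u_0$ and $\cE_0$, since $e$ is bounded and continuous on $[v_*,\infty)$. A diagonal sequence satisfies \eqref{ass:data}.\qed

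\section{Global Expanding Flows}\label{app:flows}

We prove the existence statement in Theorem \ref{thm:global}$(ii)$. The argument is that of Lax \cite{Lax}, combined with an approximation that handles the vacuum and the limited regularity of $P$.

\subsection{Smooth approximations}
The function $c=\sqrt{-P'}$ is positive and nonincreasing. Choose smooth nonincreasing functions $c_k$ on $\R$ with $1/k\le c_k\le C$, such that $c_k\ge c$ and $c_k\to c$ almost everywhere on $[v_*,\infty)$. Define $\Phi_k,P_k,e_k$ by
\[
\Phi_k'=-c_k,\qquad P_k'=-c_k^2,\qquad e_k'=-P_k ,
\]
with the same values at $v_*$ as $\Phi,P,e$. On $[v_*,\infty)$ they converge locally uniformly to $\Phi,P,e$, and $e_k\ge e\ge0$. In the variables $r_\pm=u\pm\Phi_k(v)$, System \eqref{eq:euler} with pressure $P_k$ reads
\begin{equation}\label{eq:riemann}
(\pa_t\pm c_k(v)\pa_y)\,r_\pm=0 .
\end{equation}
We solve it for $y\in\R$. Let $M$ be a bound for $|u_0\pm\Phi(v_0)|$. As data we take the nondecreasing functions equal to $u_0\pm\Phi(v_0)$ on $(\eta_k,1-\eta_k)$, to $-M$ on the left and to $M$ on the right, mollified at scale $\eta_k$. Then $r_+=r_-$ at $y=0,1$, and $v_*\le v\le\Phi_k^{-1}(0)$ initially. Since $v_0$ is bounded, $\Phi_k^{-1}(\Phi(v_0))\to v_0$ uniformly. We can therefore choose $\eta_k$ so small that the initial values of $u$, $v$ and $e_k(v)$ converge in $L^2(0,1)$ to $u_0$, $v_0$ and $e(v_0)$.

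Differentiating \eqref{eq:riemann} shows that $A_\pm=\sqrt{c_k(v)}\,\pa_yr_\pm$ satisfy
\[
(\pa_t\pm c_k\pa_y)A_\pm=\frac{c_k'}{2c_k^{3/2}}\,A_\pm^2\le0 .
\]
Hence $0\le A_\pm\le\sup A_\pm(0)$, and the smooth solution $(u_k,v_k)$ is global. Its Riemann invariants are nondecreasing in $y$ and bounded by $M$. In particular $\pa_tv_k=\pa_yu_k\ge0$. Thus $v_k\ge v_*$ everywhere, and $-M\le\Phi_k(v_k)\le0$ at $y=0,1$.

The functions $P_k\circ\Phi_k^{-1}$ have slope $c_k\circ\Phi_k^{-1}\le C$, and they converge to $P\circ\Phi^{-1}$ on $(0,\Phi(v_*)]$. Hence their values at zero tend to zero. Since $\Phi_k^{-1}(0)\to\infty$, their slopes tend to zero uniformly on $[-M,0]$. We conclude that $P_k(v_k)$ is uniformly bounded and that
\begin{equation}\label{eq:boundary}
P_k(v_k)\to0\quad\text{at }y=0,1,\text{ uniformly in }t .
\end{equation}

\subsection{Passage to the limit}
By \eqref{eq:riemann} and monotonicity, $\|\pa_tr_\pm\|_{L^1}\le2CM$. By the theorems of Helly and Arzel\`a--Ascoli, a subsequence of the Riemann invariants converges in $L^2(0,1)$, locally uniformly in time. Call the limits $r_\pm$, and put $u=\frac12(r_++r_-)$ and $\xi=\xi_0+\int_0^tu$. Then $\xi\in C^1([0,\infty);L^2)$, Condition (E1) holds, and $v_k(t)\to\pa_y\xi(t)$ in the sense of distributions.

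Fix $t$, and let $y$ be a continuity point of both $r_\pm(t)$. Put $s=\frac12(r_+-r_-)(t,y)$. By monotonicity, $\Phi_k(v_k(t,\cdot))$ is arbitrarily close to $s$ on a sufficiently small neighborhood of $y$, for all large $k$. If $s>0$, it follows that $\xi(t,\cdot)$ has derivative $\Phi^{-1}(s)=\lim_kv_k(t,y)$ at $y$. If $s\le0$, its derivative at $y$ is infinite, and this can happen only on a null set. Hence $v_k(t)\to v(t)$ almost everywhere.

Now integrate the momentum equation for $(u_k,v_k)$ over $(0,t)\times(y,1)$. Bounded convergence and \eqref{eq:boundary} give (E2). The energy flux $u_kP_k(v_k)$ at $y=0,1$ tends to zero by \eqref{eq:boundary}, and $e_k\ge0$. Fatou's lemma then gives (E3).\qed

\end{document}
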